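\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[matrix,arrow,curve]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\CDach}{\widehat{\mathbb{C}}}
\newcommand{\img}{\operatorname{IMG}}
\newcommand{\post}{\operatorname{post}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}

\begin{document}

\title{Iterated monodromy groups of rational maps can be torsion}
\author{Claude}
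\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Burnside problem for iterated monodromy groups of rational maps: there are postcritically-finite rational maps whose $\img$ is an infinite torsion group. The examples form an explicit family. The first has degree $32$ and its $\img$ is a $2$-group. All but at most three of these groups have exponential growth, although none contains a free semigroup. Furthermore, every non-constant rational function with algebraic coefficients is a right factor of a map with torsion $\img$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nekrashevych attached to each postcritically-finite rational map $f$ its \emph{iterated monodromy group} $\img(f)$, see \cite{Nek05,Nek11}. This is an infinite, finitely generated, self-similar group, from which the dynamics of $f$ on its Julia set can be recovered. Many unusual properties of self-similar groups occur in this class. For instance, $\img(z^2+i)$ has intermediate growth \cite{BP}, and $\img(z^2-1)$ is an amenable group of exponential growth \cite{GZ,BV}. For recent work relating algebraic properties of such groups to the topology of the limit space, see \cite{MNZ}.

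The property that first drew attention to self-similar groups is missing from this list. The groups of Grigorchuk \cite{Gri} and Gupta--Sidki \cite{GS} were built as answers to the Burnside problem: they are finitely generated and infinite, and each of their elements has finite order. Both are iterated monodromy groups of dynamical systems on one-dimensional orbispaces \cite{Nek11}. One is led to the Burnside problem for rational maps.

\begin{question*}
Can the iterated monodromy group of a postcritically-finite rational map be a torsion group?
\end{question*}

To our knowledge this has been open, and the known results point to a negative answer. A loop around a periodic critical point has infinite order. This rules out all polynomials and, more generally, all maps with non-empty Fatou set. The $\img$ of a Latt\`es map contains $\Z^2$. For the remaining maps the closest work is that of Hlushchanka and Meyer \cite{HM}. They obtain an element of infinite order from an invariant edge along which the local degrees are suitably constant \cite[Theorem~6.2]{HM}, and use it to construct free semigroups.

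We show that the answer is positive. Let $L_n$ be the Latt\`es map induced on the $x$-coordinate by multiplication by $n$ on the elliptic curve $y^2=x^3-x$. For example,
\[
L_2(z)=\frac{(z^2+1)^2}{4z(z^2-1)},\qquad L_4=L_2\circ L_2 .
\]
Define
\begin{equation}\label{eq:fn}
f_n=\frac12\Bigl(L_n+\frac1{L_n}\Bigr).
\end{equation}

\begin{theorem}\label{thm:torsion}
Let $n\geq4$ be even. Then $f_n$ is a postcritically-finite rational map of degree $2n^2$, and $\img(f_n)$ is an infinite torsion group. If $n$ is a power of $2$, it is a $2$-group. Moreover, there are constants $C,\kappa>0$ such that every element $g\neq1$ of word length $|g|$ satisfies $\ord(g)\leq C|g|^\kappa$.
\end{theorem}

The Julia set of $f_n$ is the whole sphere. So by \cite[Theorem~6.4.4]{Nek05} these are contracting torsion groups whose limit space is the $2$-sphere.

In \cite{GZ} and \cite{HM}, exponential growth is proved by exhibiting a free semigroup. Our groups contain none, but they can still be large.

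\begin{theorem}\label{thm:growth}
If $n\geq10$ is even, then the torsion group $\img(f_n)$ has exponential growth.
\end{theorem}

The maps $f_n$ have very special monodromy. The next result, in the spirit of Bely\u{\i}'s theorem, shows that torsion is far more widespread than this suggests.

\begin{theorem}\label{thm:factor}
For every non-constant $h\in\Qbar(z)$ there is $R\in\Qbar(z)$ such that $R\circ h$ is postcritically-finite and $\img(R\circ h)$ is an infinite torsion group.
\end{theorem}

Our starting point is the main idea of \cite{HM}. There the monodromy action is read off from a tiling of a polyhedral sphere, with the generators rotating the \emph{flowers} of tiles around the vertices. A word that passes straight through every flower along an invariant edge shifts the tiles along that edge, and so has infinite order. We use this mechanism in reverse. The tiling of $f_n$ is chosen so that lifting a closed curve never makes it longer, and so that the length could only be kept by a curve running along a straight line. Such a line must pass through a certain flower, and at the next level it leaves this flower at a right angle. Hence all curves shrink, and torsion follows. A second device from \cite{HM}, a power of a generator that fixes flowers of one degree and rotates those of another, is behind Theorem~\ref{thm:growth}.

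Two further ideas are borrowed. Proving torsion by shortening goes back to \cite{Gri}. Replacing the identity map by a contraction homotopic to it is standard in the theory of topological models, see \cite{Nek14}.

Section~\ref{sec:background} collects standard material. The maps $f_n$ are constructed in Section~\ref{sec:construction}, and Section~\ref{sec:tiles} describes lifts of closed curves in terms of their tilings. Section~\ref{sec:shorten} contains the main estimate. In Section~\ref{sec:criterion} we give a criterion for torsion and deduce Theorem~\ref{thm:torsion}. Theorems~\ref{thm:growth} and~\ref{thm:factor} are proved in Sections~\ref{sec:growth} and~\ref{sec:factor}.

\subsection{Notation}
Throughout, $P=\{-1,1,\infty\}\subset\CDach$. We write $F^k$ for the $k$-th iterate of a map $F$ and $\deg(F,z)$ for its local degree at $z$. In a product of loops the left factor is traversed first. Groups of isometries act on the left.

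\section{Background}\label{sec:background}

\subsection{Admissible maps}
The \emph{postcritical set} $\post(F)$ of a rational map $F$ is the union of the forward orbits of its critical values. The map is \emph{postcritically-finite} if this set is finite. We refer to \cite{Mil,BM} for background, including orbifolds and Latt\`es maps.

Let $N$ be a positive multiple of $4$. Put $\nu(\pm1)=4$, $\nu(\infty)=N$, and $\nu(z)=1$ for $z\notin P$.

\begin{definition}
A non-constant rational map $F$ is \emph{$N$-admissible} if $\deg(F,z)\,\nu(z)$ divides $\nu(F(z))$ for all $z\in\CDach$.
\end{definition}

Such a map has all its critical values in $P$ and satisfies $F(P)\subset P$. In particular it is postcritically-finite. A composition of $N$-admissible maps is $N$-admissible. Only $N=4$ is needed for Theorems~\ref{thm:torsion} and~\ref{thm:growth}.

\subsection{Iterated monodromy group and closed lifts}\label{subsec:img}
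Let $F$ be $N$-admissible, and fix $w_0\in\CDach\setminus P$. The group $\pi_1(\CDach\setminus P,w_0)$ acts on each set $F^{-k}(w_0)$ by path lifting, and thus on the rooted tree with these sets as levels. For $\deg F\geq2$, the group $\img(F)$ is the quotient by the kernel of this action. It makes no difference if $P$ is larger than $\post(F)$. The action is transitive on every level, so $\img(F)$ is infinite.

Let $\gamma$ be a closed curve in $\CDach\setminus P$ and $y\in F^{-1}(\gamma(0))$. Starting at $y$, lift $\gamma$ by $F$ repeatedly until the lift first ends at $y$. The result is a closed curve in $\CDach\setminus P$, called a \emph{closed lift} of $\gamma$ by $F$. Its \emph{degree} is the number of repetitions. The degrees of the closed lifts by $F^k$ are the lengths of the cycles of $\gamma$ on the $k$-th level. A closed lift by $F\circ F'$ is a closed lift by $F'$ of a closed lift by $F$, and the degrees multiply.

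Let $T$ be the quotient of $\pi_1(\CDach\setminus P,w_0)$ obtained by killing the $\nu(w)$-th power of a small loop around each $w\in P$. It is the $(4,4,N)$ triangle group. The cycle lengths of a small loop around $w$ are the local degrees of $F^k$ over $w$, and these divide $\nu(w)$. Hence \emph{the action on the tree factors through $T$}.

\subsection{Growth of groups}
Let $G$ be a group with a fixed finite generating set, and let $|g|$ be the word length of $g\in G$. Then $G$ has \emph{exponential growth} if there is $\alpha>0$ such that $\#\{g:|g|\leq r\}\geq e^{\alpha r}$ for all large $r$. The choice of generators is irrelevant.

\subsection{Isometries of CAT(0) spaces}\label{subsec:cat}
Let a group $T$ act properly and cocompactly by isometries on a proper CAT(0) space $(X,d)$. The \emph{translation length} of $t\in T$ is $\|t\|=\inf_x d(x,tx)$. It depends only on the conjugacy class of $t$. A \emph{geodesic line} is an isometric embedding $\sigma\colon\R\to X$. We use the following facts from \cite[II.6.6, II.6.8, II.6.10]{BH}.
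\begin{enumerate}[label=(\arabic*)]
\item For every $x\in X$ we have $\|t\|=\lim_{j\to\infty}d(x,t^jx)/j$.
\item If $\|t\|=0$, then $t$ has a fixed point. If $\|t\|>0$, then $t$ has an \emph{axis}, that is, a geodesic line $\sigma$ with $t\sigma(s)=\sigma(s+\|t\|)$.
\item There is $\ell_0>0$ such that $\|t\|<\ell_0$ implies $\|t\|=0$.
\end{enumerate}

\section{Construction of the maps $f_n$}\label{sec:construction}

From now on $n\geq4$ is a fixed even integer and $f=f_n$. As is done for the examples in \cite{HM}, we obtain $f$ from a map between two polyhedral spheres.

Call the points $x+iy\in\Z[i]$ \emph{vertices}. A vertex has \emph{type $a$} if $x$ is odd and $y$ is even, \emph{type $b$} if $x$ is even and $y$ is odd, and \emph{type $c$} if $x+y$ is even. Cut each unit square of the grid along the diagonal joining its vertices of types $a$ and $b$. The resulting triangles are the \emph{tiles}. Let $Y$ be the tile with vertices $0,1,i$.

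Let $\Gamma$ be the group of orientation-preserving isometries of $\C$ that map vertices to vertices of the same type. It consists of the translations by $2\Z[i]$, the half-turns about all vertices, and the quarter-turns about the vertices of types $a$ and $b$. The quotient $\Delta=\C/\Gamma$ consists of two copies of $Y$ glued along their boundaries. The subgroup
\[
\Gamma'=\{z\mapsto\pm z+2n\lambda:\lambda\in\Z[i]\}
\]
has index $2n^2$ in $\Gamma$. The quotient $\Delta'=\C/\Gamma'$ is a pillow made of two copies of the square $Q=[0,n]+i[0,n]$. Our map is the natural projection $\Delta'\to\Delta$, once both surfaces are identified with $\CDach$ as follows.

Let $\wp$ be the Weierstrass function of the lattice $2\Z[i]$, multiplied by a constant so that $\wp(1)=1$. It maps the unit square homeomorphically onto the closed lower half-plane, and its corners $0,1,1+i,i$ to $\infty,1,0,-1$. We have $L_n(\wp(z))=\wp(nz)$. The quarter-turn about $1$ descends under $\wp$ to a M\"obius map that fixes $\pm1$ and exchanges $0$ and $\infty$, that is, to $w\mapsto1/w$. Therefore the maps
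\[
\pi(z)=\frac12\Bigl(\wp(z)+\frac1{\wp(z)}\Bigr),\qquad \pi'(z)=\wp(z/n)
\]
identify $\Delta$ and $\Delta'$, respectively, with $\CDach$. By \eqref{eq:fn},
\begin{equation}\label{eq:semi}
f\circ\pi'=\pi .
\end{equation}

Both $\pi$ and $\pi'$ commute with complex conjugation. The map $\pi$ sends $Y$ homeomorphically onto the closed lower half-plane, and it sends the vertices of types $a,b,c$ to $1,-1,\infty$. The map $\pi'$ sends $Q$ homeomorphically onto the same half-plane, with
\begin{equation}\label{eq:corners}
\pi'(0)=\infty,\quad\pi'(n)=1,\quad\pi'(n+ni)=0,\quad\pi'(ni)=-1 .
\end{equation}

The local degree of $\pi$ is $4$ at the vertices of types $a$ and $b$, is $2$ at those of type $c$, and is $1$ elsewhere. The local degree of $\pi'$ is $2$ on $n\Z[i]$ and $1$ elsewhere. Since $n$ is even, the points of $n\Z[i]$ have type $c$. So \eqref{eq:semi} gives the following ramification portrait, in which each bullet stands for a set of critical points.
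\begin{equation}\label{eq:portrait}
\xymatrix{
\bullet\ar[r]^{4:1} & 1\ar[dr] & & \\
\bullet\ar[r]^{4:1} & -1\ar[r] & \infty\ar@(ul,ur)[] & \bullet\ar[l]_{2:1}
}
\end{equation}
Every preimage of $\pm1$ has local degree $4$. The four corners $-1,0,1,\infty$ of the pillow are mapped to $\infty$ with local degree $1$. All other preimages of $\infty$ have local degree $2$.

Thus $f$ has degree $2n^2$, its postcritical set is $P$, and it is $N$-admissible for every multiple $N$ of $4$. No critical point is periodic, so the Julia set is $\CDach$.

\section{Tiles, flowers, and closed lifts}\label{sec:tiles}

Fix a multiple $N$ of $4$. Let $p\colon X\to\CDach=\Delta$ be the universal covering of the orbifold $(\CDach,\nu)$, with deck group $T$. We pull back the flat metric and the two tiles of $\Delta$ to $X$. The points of $p^{-1}(P)$ are the \emph{vertices} of $X$, and $X^\circ$ denotes their complement. The \emph{flower} of a vertex is the union of the tiles that contain it.

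A flower over $\pm1$ consists of $8$ tiles with total angle $2\pi$ at the center, so it is flat. A flower over $\infty$ consists of $2N$ tiles with total angle $N\pi$. As $X$ is simply connected and all total angles are at least $2\pi$, it is a CAT(0) space \cite[II.5.4, II.5.6]{BH}. The group $T$ acts on it properly and cocompactly. The action is free on $X^\circ$, and the stabilizer of a vertex is cyclic of order $4$ or $N$. A generator of this stabilizer rotates the flower by $\pi/2$ over $\pm1$, and by $\pi$ over $\infty$.

\begin{definition}
A closed curve $\gamma$ in $\CDach\setminus P$ \emph{represents} $t\in T$ if it has a lift to $X^\circ$ that joins a point $x$ to $tx$. The \emph{length} of $\gamma$ is $\ell(\gamma)=\|t\|$.
\end{definition}

The elements represented by $\gamma$ form a conjugacy class, which depends only on the free homotopy class of $\gamma$. So $\ell(\gamma)$ is well defined.

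The map $\pi$ is the universal covering of the orbifold with orders $4,4,2$ at $1,-1,\infty$. Since $N$ is even, there are a branched covering $D\colon X\to\C$ and an epimorphism $T\to\Gamma$, $t\mapsto\bar t$, with
\[
\pi\circ D=p,\qquad D(tx)=\bar t\,D(x).
\]
The map $D$ is an isometry on each tile. It is a local isometry except at the vertices over $\infty$, whose flowers it wraps $N/2$ times around their images. Put
\[
p'=\pi'\circ D,\qquad T'=\{t\in T:\bar t\in\Gamma'\}.
\]
Then $f\circ p'=p$. For $x\in X^\circ$ we have $p'(tx)=p'(x)$ if and only if $t\in T'$. Let $m(t)$ be the least $m\geq1$ with $t^m\in T'$.

\begin{lemma}\label{lem:m}
Let $t\in T$.
\begin{enumerate}[label=(\arabic*),font=\normalfont]
\item We have $m(t)\leq n$, and $m(t)$ divides $\lcm(4,n)$.
\item If $m(t)\geq3$ and $z\in\C$, then $z$ and $\bar tz$ do not both lie in $n\Z[i]$.
\end{enumerate}
\end{lemma}

\begin{proof}
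(1) If $\bar t$ is a translation, then $\bar t^{\,n}\in\Gamma'$. Otherwise $\bar t^{\,4}=1$.

(2) Suppose $z,\bar tz\in n\Z[i]$. A quarter-turn in $\Gamma$ maps $2\Z[i]$ to $1+i+2\Z[i]$, so $\bar t$ is not a quarter-turn. It is therefore a half-turn or a translation by an element of $n\Z[i]$. In both cases $\bar t^{\,2}\in\Gamma'$.
\end{proof}

Next we fold the pillow $\Delta'$ onto $\Delta$. Let $r\colon Q\to nY$ be the nearest point projection. It is the identity on the triangle $nY$, and it projects the other half of $Q$ orthogonally onto the diagonal $[n,ni]$. It is $1$-Lipschitz and maps $\partial Q$ to $\partial(nY)$. So we can define a continuous map $\iota\colon\CDach\to\CDach$ by
\[
\iota(\pi'(z))=\pi\bigl(r(z)/n\bigr)\quad\text{for }z\in Q,\qquad\iota(\overline w)=\overline{\iota(w)} .
\]
Let $K=\iota\circ\pi'\colon\C\to\Delta$, where $\Delta$ carries its flat metric.

\begin{lemma}\label{lem:fold}
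These maps have the following properties.
\begin{enumerate}[label=(\arabic*),font=\normalfont]
\item For $w\in P$ we have $\iota^{-1}(w)=\{w\}$. As a self-map of $\CDach\setminus P$, the map $\iota$ is homotopic to the identity.
\item The map $K$ is $(1/n)$-Lipschitz.
\item Let $\Lambda\subset\C$ be a straight line. If $K$ multiplies the length of every segment of $\Lambda$ by exactly $1/n$, then $\Lambda$ contains a point $z$ with $\pi'(z)=\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim holds because each vertex of $nY$ is its own only preimage under $r$. By \eqref{eq:corners}, the map $\iota$ preserves both closed half-planes and each of the three arcs into which $P$ divides $\R\cup\{\infty\}$. Identify both half-planes with $Y$ by means of $\pi$ and $\overline\pi$, and take the straight-line homotopy from the identity to $\iota$. The two halves of this homotopy agree on $\R\cup\{\infty\}$. The vertices of $Y$ are extreme points, so no other point is moved through them.

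(2) On each square of the grid $n\Z[i]$, the map $K$ is the composition of an isometry onto $Q$, the map $r/n$, and a length-preserving map of $Y$ onto a face of $\Delta$.

(3) For $\zeta\in\C$ let $\Omega(\zeta)$ be the open diamond $\{\zeta+x+iy:|x|+|y|<n\}$. Suppose $\Lambda$ meets $\Omega(\zeta)$ for some $\zeta\in n+ni+2n\Z[i]$. The two axes divide this diamond into four closed quadrants. On each quadrant, $K$ is the orthogonal projection onto the corresponding side of the diamond, followed by a map that multiplies lengths by $1/n$. A short final piece of the segment $\Lambda\cap\Omega(\zeta)$ lies in one quadrant and ends on the corresponding side. It is not parallel to that side, so its length is multiplied by less than $1/n$. This is a contradiction.

Hence $\Lambda$ lies in the complement of these diamonds, which is the union of the closed diamonds $\overline{\Omega(\zeta)}$ with $\zeta\in2n\Z[i]$. Two of these meet only in a common corner, and $\pi'$ maps the corners to $\pm1$. Being connected and unbounded, $\Lambda$ contains such a corner.
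\end{proof}

\begin{lemma}\label{lem:I}
There are a $(1/n)$-Lipschitz map $I\colon X\to X$ and a homomorphism $\varphi\colon T'\to T$ such that
\[
p\circ I=\iota\circ p'=K\circ D,\qquad I(ux)=\varphi(u)I(x)\quad\text{for }u\in T',\ x\in X .
\]
\end{lemma}

\begin{proof}
Since $f(P)\subset P$, the map $\iota\circ p'$ sends $X^\circ$ into $\CDach\setminus P$. We claim that it lifts through the regular covering $p\colon X^\circ\to\CDach\setminus P$. The fundamental group of $X^\circ$ is normally generated by small loops around the vertices. So it suffices to check that the image of a small loop around a vertex $v$ represents $1\in T$.

If $p'(v)\notin P$, this image is null-homotopic. If $p'(v)\in P$, then $p(v)=\infty$ and $f$ is unramified at $p'(v)$. Hence $p'$ has local degree $N$ at $v$. By Lemma~\ref{lem:fold}(1) the image winds $N$ times around $p'(v)$, and $\nu(p'(v))$ divides $N$. This proves the claim.

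Let $I\colon X^\circ\to X^\circ$ be a lift. The maps $p$ and $D$ preserve lengths of paths, so $I$ multiplies them by at most $1/n$. A path in $X$ can be pushed off the vertices at an arbitrarily small cost in length. Thus $I$ is $(1/n)$-Lipschitz and extends to $X$. For $u\in T'$ the map $I\circ u$ is another lift of $\iota\circ p'$. So it equals $\varphi(u)\circ I$ for a unique $\varphi(u)\in T$, and uniqueness shows that $\varphi$ is a homomorphism.
\end{proof}

\begin{lemma}\label{lem:lifts}
Let $\gamma_1$ be a closed lift of $\gamma$ by $f$. Then $\gamma$ represents an element $t$ such that $\gamma_1$ has degree $m(t)$ and represents $\varphi(t^{m(t)})$.
\end{lemma}

\begin{proof}
Choose $x\in X^\circ$ with $p'(x)=\gamma_1(0)$. Then $p(x)=\gamma(0)$. Let $\widetilde\gamma$ be the lift of $\gamma$ that starts at $x$, and let $tx$ be its endpoint. The concatenation of $\widetilde\gamma,t\widetilde\gamma,\dots,t^{j-1}\widetilde\gamma$ projects under $p'$ to the lift by $f$ of $j$ repetitions of $\gamma$. This projection is closed exactly when $t^j\in T'$. So the degree of $\gamma_1$ is $m=m(t)$.

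For $j=m$, the map $I$ sends the concatenation to a lift of $\iota\circ\gamma_1$ that joins $I(x)$ to $\varphi(t^m)I(x)$. Finally, $\iota\circ\gamma_1$ is freely homotopic to $\gamma_1$ by Lemma~\ref{lem:fold}(1).
\end{proof}

\section{Lifting shortens closed curves}\label{sec:shorten}

A closed lift runs over a curve at most $n$ times, and $I$ divides lengths by at least $n$. So lifting does not increase length. We now show that it strictly decreases positive lengths.

For a geodesic line $\sigma$ in $X$ and $\rho>0$ define
\[
e_\rho(\sigma)=\frac{2\rho}{n}-d\bigl(I\sigma(-\rho),I\sigma(\rho)\bigr).
\]
Since $I$ is $(1/n)$-Lipschitz, $e_\rho(\sigma)$ is non-negative and non-decreasing in $\rho$. It is continuous in $\sigma$ with respect to locally uniform convergence, and $e_\rho(u\sigma)=e_\rho(\sigma)$ for $u\in T'$. We call $\sigma$ \emph{taut} if $e_\rho(\sigma)=0$ for all $\rho$. In this case
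\begin{equation}\label{eq:taut}
d\bigl(I\sigma(s),I\sigma(s')\bigr)=|s-s'|/n\qquad\text{for all }s,s'\in\R .
\end{equation}

\begin{lemma}\label{lem:key}
Let $\sigma$ be a geodesic line and let $t\in T$ satisfy $m(t)\geq3$. Then $\sigma$ and $t\sigma$ are not both taut.
\end{lemma}

\begin{proof}
Assume that both are taut.

\smallskip
\emph{Step 1: $D\sigma$ is a straight line.} The path $D\sigma$ is polygonal and has unit speed. Suppose that it has a corner at time $s$, at the point $z=D\sigma(s)$. Then $D(t\sigma)=\bar tD\sigma$ has a corner at $\bar tz$. By Lemma~\ref{lem:m}(2) one of these two points lies outside $n\Z[i]$. We treat the case $z\notin n\Z[i]$; in the other case the same argument applies to $t\sigma$.

We have $\pi'(z)\notin P$, hence $K(z)\notin P$. So $p$ is an isometry near $I\sigma(s)$. For small $\varepsilon>0$, Lemma~\ref{lem:I} and Lemma~\ref{lem:fold}(2) give
\[
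d\bigl(I\sigma(s-\varepsilon),I\sigma(s+\varepsilon)\bigr)\leq\frac1n\,\bigl|D\sigma(s-\varepsilon)-D\sigma(s+\varepsilon)\bigr|<\frac{2\varepsilon}{n}.
\]
This contradicts \eqref{eq:taut}.

\smallskip
\emph{Step 2: $\sigma$ passes through a vertex $v$ with $p'(v)=\pm1$.} By \eqref{eq:taut}, the path $K\circ D\sigma=p\circ I\sigma$ has speed $1/n$. The claim follows from Step~1 and Lemma~\ref{lem:fold}(3).

\smallskip
\emph{Step 3: $I\sigma$ makes a right angle at $I(v)$.} Write $v=\sigma(s)$ and $x_\pm=\sigma(s\pm\varepsilon)$ for a small $\varepsilon>0$. Since $p(v)=f(\pm1)=\infty$, the stabilizer of $v$ is generated by a rotation $u$ of its flower by the angle $\pi$. The isometry $\bar u$ is the half-turn about $D(v)\in n\Z[i]$, so $u\in T'$. As $D\sigma$ is straight, $D(x_+)=\bar uD(x_-)$. Therefore
\[
x_+=u^jx_-\quad\text{for some \emph{odd} }j .
\]

The circular arc of angle $\pi$ from $x_-$ to $ux_-$ projects under $p'$ to a small loop that winds once around $p'(v)=\pm1$. By Lemma~\ref{lem:fold}(1), so does the image of this loop under $\iota$. Hence $\varphi(u)$ rotates the flower of $I(v)$ by $\pm\pi/2$. This flower is flat, because $I(v)$ lies over $\pm1$. Since $j$ is odd, the point $I(x_+)=\varphi(u)^jI(x_-)$ is obtained from $I(x_-)$ by a quarter-turn about $I(v)$. Consequently
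\[
d\bigl(I(x_-),I(x_+)\bigr)=\sqrt2\;d\bigl(I(x_-),I(v)\bigr)\leq\frac{\sqrt2\,\varepsilon}{n}<\frac{2\varepsilon}{n},
\]
again contradicting \eqref{eq:taut}.
\end{proof}

\begin{prop}\label{prop:contract}
There is $\theta<1$, depending only on $n$ and $N$, such that $\ell(\gamma_1)\leq\theta\,\ell(\gamma)$ for every closed curve $\gamma$ in $\CDach\setminus P$ and every closed lift $\gamma_1$ of $\gamma$ by $f$.
\end{prop}

\begin{proof}
We first make Lemma~\ref{lem:key} uniform. Let $T_0$ be the group of all $t\in T$ for which $\bar t$ is a translation by an element of $2n\Z[i]$. It is contained in $T'$, and it is normal and of finite index in $T$. By the Arzel\`a--Ascoli theorem it acts cocompactly on the space of geodesic lines.

Fix $t$ with $m(t)=n$. The sets
\[
\{\sigma: e_j(\sigma)+e_j(t\sigma)>1/j\},\qquad j\in\N,
\]
are open, $T_0$-invariant, and increasing in $j$. By Lemma~\ref{lem:key} they cover the space of geodesic lines, so one of them is the whole space. These sets and the number $m(t)$ depend only on the coset $T_0t$. Hence there is $\rho\in\N$ such that
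\begin{equation}\label{eq:uniform}
e_\rho(\sigma)+e_\rho(t\sigma)>1/\rho\quad\text{for all $\sigma$ and all $t$ with $m(t)=n$.}
\end{equation}

By Lemma~\ref{lem:lifts} it suffices to compare $\|u\|$ with $\|t\|$, where $t\in T$, $m=m(t)$, and $u=\varphi(t^m)$. If $t$ fixes a point $x$, then $u$ fixes $I(x)$, and both translation lengths vanish. Otherwise let $\sigma$ be an axis of $t$. The path $\eta=I\sigma$ is $(1/n)$-Lipschitz and satisfies $\eta(s+m\|t\|)=u\,\eta(s)$. Thus $\|u\|\leq m\|t\|/n$. If $m<n$, this gives $\|u\|\leq(1-1/n)\|t\|$.

By Lemma~\ref{lem:m}(1), the only remaining case is $m=n$. Let $\sigma_s=\sigma(s+\cdot)$ and $e(s)=e_\rho(\sigma_s)$. Since $t\sigma_s=\sigma_{s+\|t\|}$, inequality \eqref{eq:uniform} says that $e(s)+e(s+\|t\|)>1/\rho$. The function $e$ is bounded, so
\[
\int_0^Se(s)\,ds\geq\frac{S}{2\rho}-O(1)\qquad\text{as }S\to\infty .
\]
For $s_0\in[0,2\rho]$, apply the triangle inequality to the points of $\eta$ at the times in $s_0+\rho+2\rho\Z$ between $0$ and $S$. Averaging over $s_0$ gives
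\begin{align*}
d(\eta(0),\eta(S))&\leq\frac1{2\rho}\int_0^Sd\bigl(\eta(s-\rho),\eta(s+\rho)\bigr)\,ds+O(1)\\
&=\frac1{2\rho}\int_0^S\Bigl(\frac{2\rho}n-e(s)\Bigr)ds+O(1)
\leq S\Bigl(\frac1n-\frac1{4\rho^2}\Bigr)+O(1).
\end{align*}
Take $S=jn\|t\|$, so that $\eta(S)=u^j\eta(0)$. Dividing by $j$ and letting $j\to\infty$ yields $\|u\|\leq\bigl(1-n/(4\rho^2)\bigr)\|t\|$. So we may take $\theta=\max\{1-1/n,\;1-n/(4\rho^2)\}$.
\end{proof}

\section{A criterion for torsion}\label{sec:criterion}

The passage from shortening to torsion does not depend on the particular map.

\begin{prop}\label{prop:criterion}
Let $F$ be an $N$-admissible map of degree at least $2$. Suppose there is $\theta\in(0,1)$ such that $\ell(\gamma_1)\leq\theta\,\ell(\gamma)$ whenever $\gamma_1$ is a closed lift of $\gamma$ by $F$. Let $M$ be a common multiple of the degrees of all closed lifts by $F$. Then $\img(F)$ is an infinite torsion group. More precisely, there is $C>0$ such that the order of each $g\neq1$ divides $NM^k$ for some $k\leq C(1+\log|g|)$.
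\end{prop}

\begin{proof}
Write $g$ as a word of length $|g|$ in the generators, and let $\gamma$ be the corresponding loop. By the triangle inequality in $X$ we have $\ell(\gamma)\leq C_1|g|$, with $C_1$ independent of $g$. Let $k\geq0$ be minimal with $\theta^kC_1|g|<\ell_0$, where $\ell_0$ is as in Section~\ref{subsec:cat}. Then $k\leq C(1+\log|g|)$ for a suitable constant $C$.

Let $\gamma_k$ be any closed lift of $\gamma$ by $F^k$. Its degree divides $M^k$. Moreover $\ell(\gamma_k)<\ell_0$, so $\gamma_k$ represents an element of $T$ with a fixed point in $X$. The order of such an element divides $N$. Since the action on the tree factors through $T$, the degree of every closed lift of $\gamma_k$ by any iterate of $F$ divides $N$.

It follows that on every level $j\geq k$ the length of each cycle of $g$ divides $NM^k$. Hence $g^{NM^k}=1$. The group is infinite by Section~\ref{subsec:img}.
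\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
The statements about the map were shown in Section~\ref{sec:construction}. By Proposition~\ref{prop:contract}, the map $f$ satisfies the hypothesis of Proposition~\ref{prop:criterion} with $N=4$. By Lemmas~\ref{lem:m} and~\ref{lem:lifts} we may take $M=\lcm(4,n)$. The bound $\ord(g)\leq 4M^{C(1+\log|g|)}$ is polynomial in $|g|$. If $n$ is a power of $2$, then so is $4M^k$.
\end{proof}

\begin{remarks}
(1) The edge $[1,\infty]$ is $f$-invariant, $f$ fixes $\infty$, and $f$ is real. So conditions (a), (b), and (d) of \cite[Section~6]{HM} hold. Condition (c) fails, because on this edge $f^2$ has both local degrees $2$ and $4$ over $\infty$. Step~3 of Lemma~\ref{lem:key} is the geometric form of this mismatch. Theorem~\ref{thm:torsion} shows that (c) cannot be dropped from \cite[Theorem~6.2]{HM}.

(2) For $n=2$ the quarter-turns have $m(t)=4>n$, and the argument breaks down. We do not know the smallest degree of a rational map with torsion $\img$.
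\end{remarks}

\section{Exponential growth of $\img(f_n)$}\label{sec:growth}

Let $G=\img(f)$, with basepoint $w_0=\pi(z_0)$, where $z_0=(1+i)/4$. This point lies in the open lower half-plane. Let $a$ be the loop that crosses to the upper half-plane through $(-1,1)$ and returns through $(1,\infty)$. Let $b$ be the loop that crosses through $(-1,1)$ and returns through $(-\infty,-1)$. These loops generate $G$, and we measure word length with respect to them.

The element $c=a^{-1}b$ is a loop around $\infty$. By \eqref{eq:portrait}, the map $f^2$ has a point of local degree $4$ over $\infty$. So $c$ has a cycle of length $4$, and $c^2\neq1$ in $G$.

For $\lambda\in2\Z[i]$ with $0\leq\operatorname{Re}\lambda,\operatorname{Im}\lambda<n$ put $y_\lambda=\pi'(z_0+\lambda)$. These points form a set $B\subset f^{-1}(w_0)$ with $n^2/4$ elements, contained in the open lower half-plane.

Suppose $g\in G$ fixes $y\in B$. Its \emph{restriction} $g|_y\in G$ is the loop that goes from $w_0$ to $y$ in the open lower half-plane, follows the lift of $g$ at $y$, and returns in that half-plane. This element records the action of $g$ on the subtree at $y$. Hence $g\mapsto g|_y$ is a well-defined homomorphism from the stabilizer of $y$ to $G$.

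\begin{lemma}\label{lem:copy}
The elements $\hat a=(ba)^n$ and $\hat b=(ab)^n$ fix every $y\in B$, and $\hat a|_y=a$, $\hat b|_y=b$.
\end{lemma}

\begin{proof}
The segment from $z_0$ to $z_0+2i$ crosses four sides of tiles. In order, their images under $\pi$ are the arcs $(-1,1)$, $(-\infty,-1)$, $(-1,1)$, and $(1,\infty)$. So this segment projects to the loop $ba$. In the same way, the segment from $z_0$ to $z_0+2$ projects to $ab$.

By \eqref{eq:semi}, the lift of $\hat a$ at $y_\lambda$ is the image under $\pi'$ of the vertical segment of length $2n$ starting at $z_0+\lambda$. This is a closed curve. By \eqref{eq:corners} it leaves the lower half-plane through $(-1,0)$ and returns through $(1,\infty)$, so it gives $a$. The horizontal segment leaves through $(0,1)$ and returns through $(-\infty,-1)$, so it gives $b$.
\end{proof}

For a word $v$ in $a^{\pm1},b^{\pm1}$, let $\hat v$ be obtained by substituting $\hat a$ and $\hat b$ for $a$ and $b$. Then $\hat v$ fixes $B$ pointwise and $\hat v|_y=v$ for all $y\in B$.

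The element $c^2$ acts trivially around the preimages of $\infty$ of local degree $2$, but its restriction at the corner $\infty$ of the pillow is non-trivial. It can therefore serve as a switch, like the element $b^8$ in \cite[Section~5]{HM}.

\begin{lemma}\label{lem:switch}
For every $y\in B$ there is a word $v_y$ such that $s_y=v_yc^2v_y^{-1}$ fixes $B$ pointwise, $s_y|_y=c^2$, and $s_y|_{y'}=1$ for all $y'\in B\setminus\{y\}$.
\end{lemma}

\begin{proof}
Let $y=y_\lambda$. Take a loop $\omega$ in $\C\setminus\Z[i]$ that runs from $z_0$ to a small circle around $-\lambda$, goes once around this circle, and returns the way it came. The vertex $-\lambda$ has type $c$. So for a suitable orientation of the circle, $s=\pi\circ\omega$ is conjugate to $c^2$.

The lift of $s$ at $y_\mu\in B$ is the closed curve $\pi'\circ(\omega+\mu)$. It is freely homotopic to the image of a small circle around $\mu-\lambda$. The real and imaginary parts of $\mu-\lambda$ lie in $(-n,n)$. If $\mu\neq\lambda$, then $\mu-\lambda\notin n\Z[i]$, so $\pi'(\mu-\lambda)\notin P$ and $s|_{y_\mu}=1$. If $\mu=\lambda$, the lift winds twice around $\pi'(0)=\infty$, in the same direction as $s$. So $s|_y=vc^2v^{-1}$ for some word $v$. The element $s_y=\hat v^{-1}s\,\hat v$ has the required properties.
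\end{proof}

We now build words in which a positive proportion of the letters are switches that can be set independently. Counting lamp settings along a word is a familiar way to bound growth from below, see \cite{BE}.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
A \emph{pattern} is a word $W$ in $a^{\pm1},b^{\pm1}$ and in further letters $\xi_j$, $j\in J$, each of which occurs exactly once. For $\varepsilon\in\{0,1\}^J$, let $W(\varepsilon)\in G$ be obtained by substituting $c^{2\varepsilon_j}$ for $\xi_j$. Call $W$ \emph{injective} if the elements $W(\varepsilon)$ are pairwise distinct.

Let $W_0$ consist of a single letter $\xi$. It is injective since $c^2\neq1$. Given $W_k$ with index set $J$, form $W_{k+1}$ with index set $J\times B$ as follows. Replace $a$ and $b$ by $\hat a$ and $\hat b$, and replace each $\xi_j$ by
\[
\prod_{y\in B}v_y\,\xi_{(j,y)}\,v_y^{-1},
\]
the product being taken in a fixed order. By Lemmas~\ref{lem:copy} and~\ref{lem:switch}, the element $W_{k+1}(\varepsilon)$ fixes every $y\in B$, and
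\[
W_{k+1}(\varepsilon)\big|_y=W_k\bigl((\varepsilon_{(j,y)})_{j\in J}\bigr).
\]
By induction, every $W_k$ is injective.

Put $q=\#B=n^2/4$. The pattern $W_k$ has $q^k$ letters $\xi_j$. Let $l_k$ be the number of its other letters. Then $l_0=0$ and
\[
l_{k+1}\leq2n\,l_k+C_1q^k,
\]
where $C_1$ is twice the total length of the words $v_y$. For $n\geq10$ we have $2n<q$, and so $l_k\leq C_2q^k$ with $C_2=C_1/(q-2n)$. Since $|c^2|\leq4$, the ball of radius $(C_2+4)q^k$ in $G$ contains at least $2^{q^k}$ elements. These radii form a geometric sequence, so $G$ has exponential growth.
\end{proof}

The growth of $\img(f_n)$ for $n=4,6,8$ is not decided by this argument.

\section{Maps with a prescribed right factor}\label{sec:factor}

The contraction in Proposition~\ref{prop:contract} can be iterated until it outweighs the effect of any fixed admissible map. We first check that this effect is bounded.

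\begin{lemma}\label{lem:bounded}
If $F$ is $N$-admissible, then there is $C>0$ such that $\ell(\gamma_1)\leq C\ell(\gamma)$ whenever $\gamma_1$ is a closed lift of $\gamma$ by $F$.
\end{lemma}

\begin{proof}
Fix $y\in F^{-1}(w_0)$ and a path from $w_0$ to $y$ in $\CDach\setminus P$. Lifting loops at $y$ defines a homomorphism from the stabilizer of $y$ in $\pi_1(\CDach\setminus P,w_0)$ to $T$. The kernel of $\pi_1(\CDach\setminus P,w_0)\to T$ is generated by loops that are freely homotopic to the $\nu(w)$-th power of a small loop around some $w\in P$. Such a loop lifts to a loop that winds $\nu(w)/\deg(F,z)$ times around a point $z\in F^{-1}(w)$. By admissibility this number is a multiple of $\nu(z)$, so the lift is trivial in $T$.

We thus obtain a homomorphism $\psi\colon T_F\to T$, defined on a subgroup of finite index in $T$. The action on $F^{-1}(w_0)$ is transitive. So a closed lift of $\gamma$ of degree $m\leq\deg F$ represents $\psi(t^m)$ for a suitable $t$ represented by $\gamma$.

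Fix $x\in X$. By the \v{S}varc--Milnor lemma \cite[I.8.19]{BH}, the orbit maps from $T_F$ and $T$ to $X$ are quasi-isometries. A homomorphism between finitely generated groups is Lipschitz for word metrics. Hence $d(x,\psi(u)x)\leq C'd(x,ux)+C'$ for some $C'$ and all $u\in T_F$. Applying this to the powers of $u$ gives $\|\psi(u)\|\leq C'\|u\|$. As $\|t^m\|=m\|t\|$, we may take $C=C'\deg F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Bely\u{\i}'s theorem \cite{Bel} provides, for every finite set $A\subset\Qbar\cup\{\infty\}$, a non-constant $\beta\in\Qbar(z)$ such that $\beta(A)$ and the critical values of $\beta$ lie in $P$. Take $A$ to be the set of critical values of $h$. Then all critical values of $H=\beta\circ h$ lie in $P$.

Choose a M\"obius transformation $\mu$ with algebraic coefficients such that
\[
H(\mu(\infty))=0,\qquad H(\mu(1))=1,\qquad H(\mu(-1))=-1 .
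\]
Let $f=f_4$ and $F_0=f\circ H\circ\mu$. Let $N$ be $4$ times the least common multiple of the local degrees of $F_0$.

We claim that $F_0$ is $N$-admissible. Its critical values lie in $P$, and $F_0(P)=\{\infty\}$. So only points $z$ with $F_0(z)\in P$ need to be checked.
\begin{itemize}
\item Let $z=\infty$. The point $0$ is neither a critical value of $H$ nor a critical point of $f$. Hence $\deg(F_0,z)\nu(z)=N$.
\item Let $z\neq\infty$ and $F_0(z)=\infty$. Then $\nu(z)$ divides $4$, so $\deg(F_0,z)\nu(z)$ divides $N$.
\item Let $F_0(z)=\pm1$. Then $z\notin P$, and $H(\mu(z))\notin P$ because $f(P)=\{\infty\}$. Hence $\deg(F_0,z)\nu(z)=\deg(f,H(\mu(z)))=4$.
\end{itemize}
This proves the claim.

Let $\theta$ be given by Proposition~\ref{prop:contract} for this $N$, and let $C$ be given by Lemma~\ref{lem:bounded} for $F_0$. Choose $k\geq1$ with $C\theta^k<1$. The map $F=f^k\circ F_0$ is $N$-admissible, and its closed lifts satisfy $\ell(\gamma_1)\leq C\theta^k\ell(\gamma)$. By Proposition~\ref{prop:criterion}, $\img(F)$ is an infinite torsion group. Finally,
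\[
\mu\circ F\circ\mu^{-1}=(\mu\circ f^{k+1}\circ\beta)\circ h ,
\]
and conjugate maps have isomorphic iterated monodromy groups. So $R=\mu\circ f^{k+1}\circ\beta$ is as required.
\end{proof}

\end{document}
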